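\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\UMVD}{\textsc{Ultrametric Violation Distance}}
\newcommand{\CC}{\textsc{Correlation Clustering}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\eps}{\epsilon}

\title{A $(3/2+\epsilon)$-Approximation for Ultrametric Violation Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \UMVD, we are given a distance for every pair of $n$ points and must change as few of them as possible to obtain an ultrametric. The best known approximation ratio is $5$, due to Charikar and Gao [SODA, 2024].

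We give a deterministic polynomial-time $(3/2+\eps)$-approximation for every fixed $\eps>0$. This ratio is below the integrality gap of the standard linear program, which is at least $2$. We first reduce the problem, with arbitrarily small loss, to instances in which all relevant clusters have comparable sizes. We then solve these instances by a round-or-cut algorithm that builds each cluster together with the hierarchy inside it.
\end{abstract}

\tableofcontents

\section{Introduction}

An ultrametric is a distance function in which the two largest sides of every triangle are equal. It describes a hierarchical clustering: the distance between two points is the height at which their clusters merge. Measured distances rarely have this form, so one looks for the ultrametric that fits them best.

When the fit is measured by the number of altered distances, the problem is \UMVD. It was introduced by Cohen-Addad, Fan, Lee and de Mesmay~\cite{CFLM}, who gave a constant-factor approximation. Charikar and Gao~\cite{CG} reduced the factor to $5$ by pivot-based LP rounding. An, Kao, Lee and Lee~\cite{AKLL} later obtained the same factor deterministically. To our knowledge, no better factor is known.

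Inputs with two distinct values are instances of \CC, for which the ratio has recently fallen to $1.3865+\eps$~\cite{GS}. Both $5$-approximations round the standard LP, whose integrality gap is at least $2$ already for two values~\cite{CGW}. The methods that go below $2$ for \CC\ produce a single partition, whereas an ultrametric can have $n-1$ levels that must be consistent with each other. This raises the following question.
\begin{center}
\emph{Can \UMVD\ be approximated within a factor below $2$, regardless of the number of levels?}
\end{center}
We show that it can.

\subsection{Our Results}

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$, there is a deterministic $(3/2+\eps)$-approximation algorithm for \UMVD\ that runs in time $n^{2^{O(1/\eps)}}$.
\end{theorem}

Kipouridis~\cite{Kip} showed that a $\rho$-approximation for \UMVD\ yields a $6\rho$-approximation for fitting a tree metric with the fewest disagreements. The ratio for that problem therefore drops from $30$.

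\begin{corollary}
For every fixed $\eps>0$, fitting a tree metric under the $\ell_0$ objective has a polynomial-time $(9+\eps)$-approximation.
\end{corollary}

We do not determine the optimal ratio. In particular, we do not match the ratio $1.3865+\eps$ known for two distinct values. The running time is polynomial but far from practical.

\subsection{Techniques}

\paragraph{Sizes instead of levels.}
We start from a constant-factor solution $T_0$ and give each vertex $v$ a number $r(v)$ that measures the errors of $T_0$ at and around $v$. These numbers sum to $O(\OPT)$. We prove that an optimal solution places $v$ as $T_0$ does in all clusters much larger than $r(v)$. In clusters much smaller than $r(v)$, we can afford to get all pairs at $v$ wrong. So only a bounded range of cluster \emph{sizes} matters for $v$, although this range may contain many \emph{levels}. We group the vertices by $r(v)$ and insert the groups one at a time. Each pair is paid for in exactly one insertion.

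The stability statement is a hierarchical version of preclustering for \CC~\cite{CLLN,CCLLNV}. The grouping uses the shifting technique~\cite{HM}.

\paragraph{Building a cluster with its hierarchy.}
Within one range of sizes, the hierarchy inside a cluster is nearly determined by a constant number of sample points. Each other vertex only has to choose a sample point to attach to. Finding a good cluster together with its hierarchy thus becomes a dense constraint satisfaction problem. Searches for good flat clusters play a similar role in~\cite{CLPTYZ,GS}.

\paragraph{Round or cut.}
A small LP gives every pair a budget, and we greedily remove clusters whose cost is covered by these budgets. If we get stuck, we find a linear inequality that a near-optimal solution satisfies and the current LP solution violates. We use two sets of budgets. One corresponds to choosing a cluster uniformly, and the other to choosing the cluster of a random pivot. Their average is $3/2$ times the LP cost.

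Round-or-cut and the combination of these two kinds of rounding come from~\cite{CLLN,CCLLNV}. The triangle-based analysis goes back to~\cite{ACN,CMSY,CLN}, and variance inequalities are used to strengthen it in~\cite{CCLLNV,GS}. Our setting adds a new source of cost, since a pair kept inside a cluster may still get the wrong distance. We prove the resulting three-point inequality by hand.

\subsection{Further Related Work}

\paragraph{Fitting ultrametrics.}
The $\ell_\infty$ problem is solvable exactly~\cite{FKW}, and the $\ell_1$ problem has constant-factor approximations~\cite{CDKPT,AKLL}. Kernels and parameterized algorithms for the $\ell_0$ problem appear in~\cite{FGM,BLL}.

\paragraph{Correlation clustering.}
The factor $2$ was first beaten in~\cite{CLN}, and the ratio was then improved in~\cite{CLLN,CCLLNV,GS}. No ratio below $24/23$ is achievable unless $\mathrm{NP}\subseteq\mathrm{BPP}$~\cite{CCLLNV}. This lower bound also applies to \UMVD.

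\subsection{Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:algo} describes the algorithm in terms of a subroutine for an extension problem. Section~\ref{sec:framework} proves Theorem~\ref{thm:main} from the guarantee of that subroutine. Section~\ref{sec:ext} gives the subroutine, and Section~\ref{sec:triangles} proves the three-point inequality that it needs.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Ultrametric Violation Distance Problem}

The input is a set $V$ of $n\ge2$ vertices and a distance $x(u,v)>0$ for each pair of distinct vertices. Put $x(v,v)=0$, and let $\DD$ be the set of values of $x$, including $0$.

An \emph{ultrametric} on $X\subseteq V$ is a symmetric map $T:X\times X\to\DD$ with $T(v,v)=0$ and $T(u,w)\le\max\{T(u,v),T(v,w)\}$. Restricting the values to $\DD$ loses nothing, since we can round down. Allowing distinct points at distance $0$ gains nothing, since we can raise these distances to the smallest positive input value at the end.

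A pair is \emph{wrong} in $T$ if $T$ and $x$ differ on it. Let $\cost(T)$ be the number of wrong pairs and $\err_T(v)$ the number of wrong pairs containing $v$. We fix an optimal ultrametric $T^*$, of cost $\OPT$. Closed and open balls are written
\[
B_T(v,d)=\{w:T(v,w)\le d\},\qquad B_T(v,{<}d)=\{w:T(v,w)<d\}.
\]

\subsection{Basic Tools}

Call $A\subseteq X$ a \emph{$d$-block} of $T$ if $T\le d$ on $A$ and $T(v,w)\ge d$ for all $v\in A$, $w\notin A$. For each $w\notin A$, the function $T(\cdot,w)$ is then constant on $A$. The next two facts follow directly from the ultrametric inequality.

\begin{fact}[Attaching]\label{fact:attach}
Let $T$ be an ultrametric on $X$, and let $\pi:X'\to X$ and $\ell:X'\to\DD$. Then
\[
T'(v,w)=\max\{\ell(v),\ell(w),T(\pi(v),\pi(w))\}\qquad(v\ne w)
\]
is an ultrametric on $X'$. If $X'\subseteq X$ and $T(v,\pi(v))\le\ell(v)$ for all $v$, then $T'(v,w)=\max\{\ell(v),\ell(w),T(v,w)\}$.
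\end{fact}

We say that $v$ is \emph{attached to $\pi(v)$ at height $\ell(v)$}. Vertices that we do not mention are attached to themselves at height $0$. Every extension of an ultrametric by one point arises by attaching the new point to its nearest neighbor.

\begin{fact}[Substituting]\label{fact:subst}
Replacing $T$ on a $d$-block by any ultrametric with values at most $d$ gives an ultrametric.
\end{fact}

We also use a standard form of the approximation scheme for dense constraint satisfaction~\cite{AKK,BRS,RT}. Its short proof is in Appendix~\ref{app:csp}.

\begin{lemma}\label{lem:csp}
Consider $N$ variables with at most $\lambda$ labels each. Let the objective be a sum of arbitrary one-variable terms and, for each pair of variables, a term with values in $[-3,3]$. An assignment within $\gamma N^2$ of the maximum can be found deterministically in time $(N\lambda)^{O(\gamma^{-2}\log\lambda)}$ times a polynomial in the input size.
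\end{lemma}

\section{The Algorithm}\label{sec:algo}

Compute an ultrametric $T_0$ with positive distances and $\cost(T_0)\le5\,\OPT$, using the deterministic algorithm of~\cite[Corollary 2]{AKLL}. We abbreviate $\err_{T_0}$ and $B_{T_0}$ to $\err_0$ and $B_0$.

\paragraph{The scale of a vertex.}
Let $\eta=1/1000$. A ball $A$ of $T_0$ is \emph{dirty} if more than $\eta|A|$ of its vertices have $\err_0(v)>\eta|A|$. Otherwise it is \emph{clean}. Let $r(v)$ be the maximum of $\err_0(v)$ and the sizes of the dirty balls containing $v$. The maximal dirty balls are disjoint, and each has $\sum_{v\in A}\err_0(v)\ge\eta^2|A|^2$. Hence
\begin{equation}\label{eq:sumr}
\sum_v r(v)\le(1+\eta^{-2})\cdot2\,\cost(T_0)\le11\eta^{-2}\,\OPT.
\end{equation}
For $t>0$, define $U(t)=\{v:r(v)\le\eta t\}$.

\paragraph{Cells.}
Let $H_t(v)$ be the least $d\in\DD$ with $|B_0(v,d)|\ge t$. If $t>n$, let $H_t(v)=\max\DD$. In both cases $|B_0(v,{<}H_t(v))|<t$.

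Two vertices lie in the same \emph{$t$-cell} if $T_0(u,v)\le H_t(u)=H_t(v)$. This is an equivalence relation, and the common value of $H_t$ is the \emph{height} of the cell. If $T_0(u,v)<H_t(u)$, then $u$ and $v$ have the same balls from radius $T_0(u,v)$ on, so they share a cell. Consequently, for $u,v$ in different $t$-cells,
\begin{equation}\label{eq:cells}
T_0(u,v)\ge\max\{H_t(u),H_t(v)\}\quad\text{and}\quad T_0(u,v)>\min\{H_t(u),H_t(v)\}.
\end{equation}

An ultrametric on a subset of $V$ is \emph{$t$-faithful} if it equals $T_0$ on pairs in different $t$-cells and is at most the height of the cell on pairs in the same $t$-cell. We use two properties.
\begin{itemize}
\item For $s\le t$ we have $H_s\le H_t$, and $s$-cells refine $t$-cells. So an $s$-faithful ultrametric is $t$-faithful.
\item Choose in each $t$-cell an ultrametric bounded by the height of the cell, and use $T_0$ between cells. The result is a $t$-faithful ultrametric. To see this, attach every $v$ to itself at height $H_t(v)$ in $T_0$, and apply~\eqref{eq:cells} and Fact~\ref{fact:subst}.
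\end{itemize}

\paragraph{The extension problem.}
An instance consists of a set $W=U\sqcup F$, a height $H>0$, an ultrametric $T\le H$ on $U$, and integers $t\ge1$ and $K\ge2$. We put $s=t/K$ and require that
\begin{equation}\label{eq:degree}
|\{w\in W:x(v,w)<H\}|\le2t\qquad\text{for all }v\in W.
\end{equation}
The vertices of $F$ are \emph{free}. An \emph{extension} is an ultrametric $T'\le H$ on $W$ that agrees with $T$ on $U$. Let $\cost_F(T')$ be the number of its wrong pairs that contain a free vertex. The extension is \emph{local} if $|B_{T'}(v,{<}H)|\le4t$ for all $v\in F$.

\begin{theorem}\label{thm:ext}
In time $n^{\poly(K)}$ one can deterministically find an extension $T'$ such that, for every local extension $T^\circ$,
\[
\cost_F(T')\le\tfrac32\cost_F(T^\circ)+4s|F|.
\]
\end{theorem}

\paragraph{Algorithm 1.}
Let $k=\lceil220\eta^{-3}/\eps\rceil$ and $K=2^k$. For each offset $i\in\{0,\dots,k-1\}$, do the following, and return the best of the $k$ results.
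\begin{enumerate}
\item Put $t_j=2^{i+(j-1)k}$ for $j\ge0$. Let $T$ be the restriction of $T_0$ to $U(t_0)$.
\item For $j=1,2,\dots$, until $T$ is defined on all of $V$:
\begin{enumerate}
\item Put $t=t_j$ and $s=t_{j-1}$. Declare the vertices of $U(t)\setminus U(s)$ free.
\item For each $t$-cell with a free vertex, let $W$ be its intersection with $U(t)$ and let $H$ be its height. Extend $T$ to $W$ by Theorem~\ref{thm:ext}.
\item Give pairs of $U(t)$ in different $t$-cells their distance in $T_0$.
\end{enumerate}
\end{enumerate}

By induction, after round $j$ the function $T$ is a $t_j$-faithful ultrametric on $U(t_j)$, and no earlier distance has changed. The instances in step 2(b) are valid. Indeed, a free vertex has $1\le r(v)\le\eta t$, so $t>1$ and $H>0$. Moreover, every $v\in U(t)$ satisfies
\begin{equation}\label{eq:short}
|\{w\in V:x(v,w)<H_t(v)\}|\le|B_0(v,{<}H_t(v))|+\err_0(v)\le2t.
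\end{equation}
Since $r(v)\le n$, there are $O(\log n)$ rounds. The running time is $n^{\poly(K)}=n^{2^{O(1/\eps)}}$.

\section{Analytical Framework}\label{sec:framework}

We show that $T^*$ provides a good local extension in every round.

\subsection{Stability of the Optimum}

\begin{lemma}\label{lem:stable}
Let $A$ be a $d$-block of $T_0$ with $a=|A|$. Let $A'=\{v\in A:\err_0(v)\le\eta a\}$, and suppose $|A\setminus A'|\le2\eta a$. Then for every $v\in A'$, fewer than $a/4$ vertices $w\in A$ have $T^*(v,w)\ne T_0(v,w)$.
\end{lemma}

\begin{proof}
For $v\in A'$, split $\err_{T^*}(v)=\mathrm{in}(v)+\mathrm{out}(v)$ according to whether the other endpoint lies in $A'$. Let $u_0\in A'$ minimize $\mathrm{out}$. Put $\xi(v)=\err_{T^*}(v)-\mathrm{out}(u_0)$, so that $\xi(v)\ge\mathrm{in}(v)\ge0$.

We first move all of $A'$. In $T^*$, attach every vertex of $A'$ to $u_0$ at height $d$, and then substitute $T_0$ on $A'$. For $v\in A'$ and $w\notin A$ we have $T_0(v,w)=T_0(u_0,w)\ge d$. So the pair $vw$ is now correct unless $vw$ is wrong in $T_0$, or $u_0w$ is wrong in $T_0$ or in $T^*$. Thus each $v\in A'$ has at most $\mathrm{out}(u_0)+4\eta a$ wrong pairs leaving $A'$, and at most $\eta a$ inside $A'$. Optimality of $T^*$ gives
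\[
\sum_{v\in A'}\big(\mathrm{out}(v)+\tfrac12\mathrm{in}(v)\big)\le|A'|\big(\mathrm{out}(u_0)+\tfrac92\eta a\big),
\qquad\text{and hence}\qquad\sum_{v\in A'}\xi(v)\le9\eta a^2.
\]

We next move a single vertex $v\in A'$. Let $\ell\le d$ be least with $|B_0(v,\ell)\cap A|\ge a/10$. The open ball $B_0(v,{<}\ell)$ lies in $A$ and has fewer than $a/10$ vertices. By averaging, some $u\in B_0(v,\ell)\cap A'$ has $\xi(u)\le9\eta a/(0.1-2\eta)<0.092a$.

In $T^*$, attach $v$ to $u$ at height $\ell$. For $w\notin B_0(v,{<}\ell)$ we have $T_0(v,w)=\max\{\ell,T_0(u,w)\}$. So $vw$ is now correct unless $vw$ is wrong in $T_0$, or $uw$ is wrong in $T_0$ or in $T^*$. Optimality gives $\err_{T^*}(v)\le\err_{T^*}(u)+a/10+2\eta a$, and therefore $\mathrm{in}(v)\le\xi(v)<0.194a$. The number of vertices $w$ in the statement is at most $\mathrm{in}(v)+\err_0(v)+|A\setminus A'|<0.197a$.
\end{proof}

\begin{lemma}\label{lem:faithful}
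For every $t>0$, the restriction of $T^*$ to $U(t)$ is $t$-faithful. Moreover, every $v\in U(t)$ satisfies
\begin{equation}\label{eq:smallball}
|B_{T^*}(v,{<}H_t(v))\cap B_0(v,H_t(v))|\le4t.
\end{equation}
\end{lemma}

\begin{proof}
Both claims are trivial for $t>n$, so let $t\le n$. Take $u,v\in U(t)$. Every ball of $T_0$ that contains $u$ or $v$ and has more than $\eta t$ vertices is clean.

Suppose $u$ and $v$ share a cell of height $H$. Apply Lemma~\ref{lem:stable} to the ball $A=B_0(u,H)$, which has at least $t$ vertices. Some $w\in A$ has the same distances to $u$ and $v$ in $T^*$ as in $T_0$. Both distances are at most $H$, so $T^*(u,v)\le H$.

Suppose they lie in different cells, and let $d=T_0(u,v)$. The balls $B_0(u,{<}d)$ and $B_0(v,{<}d)$ are disjoint, and their union $A$ is a $d$-block. By~\eqref{eq:cells}, the larger ball has at least $t$ vertices, so it is clean. The smaller ball is clean or has at most $\eta t$ vertices. Hence Lemma~\ref{lem:stable} applies to $A$, with $u,v\in A'$. The larger ball contains at least half of $A$, so it contains a vertex $w$ with the same distances to $u$ and $v$ in $T^*$ as in $T_0$. One of these distances equals $d$ and the other is smaller. Thus $T^*(u,v)=d$.

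For~\eqref{eq:smallball}, let $H=H_t(v)$ and attach $v$ to itself at height $H$ in $T^*$. By~\eqref{eq:short}, at most $2t$ pairs become wrong. Among the vertices $w$ counted in~\eqref{eq:smallball}, all but at most $2t$ have $x(v,w)=H$, again by~\eqref{eq:short}, or have $vw$ wrong in $T_0$. More precisely, all but at most $t+\err_0(v)\le2t$ have $x(v,w)=T_0(v,w)=H$, and these pairs become correct. Optimality gives the bound $4t$.
\end{proof}

\subsection{Towards the Approximation Ratio}

The ultrametric built so far need not agree with $T^*$ inside small clusters. The next lemma shows that this costs little.

\begin{lemma}\label{lem:hybrid}
Let $s\le t$, $U=U(s)$ and $F=U(t)\setminus U$. Let $T$ be an $s$-faithful ultrametric on $U$. There is a $t$-faithful ultrametric $T^\circ$ on $U(t)$ such that:
\begin{enumerate}
\item $T^\circ$ agrees with $T$ on $U$;
\item $T^\circ$ differs from $T^*$ on at most $4s|F|$ pairs that meet $F$;
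\item for each $v\in F$, at most $4t$ vertices $w$ in the $t$-cell of $v$ have $T^\circ(v,w)<H_t(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Restrict $T^*$ to $U(t)$ and attach each $u\in U$ to itself at height $H_s(u)$. By Lemma~\ref{lem:faithful} and~\eqref{eq:cells}, the result is $t$-faithful and equals $T_0=T$ on pairs of $U$ in different $s$-cells. The part of $U$ in an $s$-cell of height $d$ is now a $d$-block. Substitute $T$ on each such block, and call the result $T^\circ$. It is $t$-faithful and satisfies item 1.

Fix $v\in F$. A pair at $v$ has changed only if its other endpoint $u$ lies in $U$ and $T^*(v,u)<H_s(u)$. Two such vertices $u,u'$ have $T^*(u,u')<\max\{H_s(u),H_s(u')\}$. By Lemma~\ref{lem:faithful} and~\eqref{eq:cells}, they share an $s$-cell. So all such vertices lie in $B_{T^*}(u,{<}H_s(u))\cap B_0(u,H_s(u))$ for any one of them, $u$. By~\eqref{eq:smallball} there are at most $4s$ of them, which proves item 2. Item 3 follows from~\eqref{eq:smallball}, because $T^\circ(v,\cdot)\ge T^*(v,\cdot)$.
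\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:ext}]
Fix an offset. Since $t_0<1$, the vertices of $U(t_0)$ have no wrong pairs in $T_0$. So pairs inside $U(t_0)$ cost nothing.

Let $F_j$ be the set of free vertices in round $j$. Let $E_j$ be the set of pairs inside $U(t_j)$ that meet $F_j$, and let $\OPT_j$ be the number of these that are wrong in $T^*$. The sets $E_j$ partition the remaining pairs.

The ultrametric $T^\circ$ of Lemma~\ref{lem:hybrid} has at most $\OPT_j+4t_{j-1}|F_j|$ wrong pairs in $E_j$. It agrees with the algorithm between cells, and it is a local extension inside each cell. By Theorem~\ref{thm:ext}, the algorithm has at most $\frac32\OPT_j+10\,t_{j-1}|F_j|$ wrong pairs in $E_j$. Its total cost is therefore at most
\[
\tfrac32\OPT+10\sum_{v:\,r(v)>0}t_{j(v)-1},
\]
where $j(v)$ is the round in which $v$ is free.

As the offset varies, the $k$ values of $t_{j(v)-1}$ are distinct powers of two, all below $r(v)/\eta$. They sum to at most $2r(v)/\eta$. By~\eqref{eq:sumr}, for some offset the second term is at most $220\eta^{-3}\OPT/k\le\eps\,\OPT$.
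\end{proof}

\section{3/2-Approximation Analysis for the Extension Problem}\label{sec:ext}

This section proves Theorem~\ref{thm:ext}. Fix a local extension $T^\circ$ that minimizes $\cost_F$.

The open balls $B_T(u,{<}H)$ partition $U$, and we call them \emph{atoms}. A \emph{unit} is an atom or a single free vertex, and $[v]$ denotes the unit of $v$. A pair of distinct vertices is \emph{active} if it contains a free vertex. A pair $e$ is \emph{negative} if it is active with $x(e)=H$, or if it joins two different atoms. All other pairs, including those of the form $vv$, are \emph{positive}.

\subsection{Pieces and the Greedy Algorithm}

A \emph{budget vector} gives each active pair $e$ a number $b_e\in[0,2]$, with $b_e\ge1$ whenever $x(e)>H$. Inactive pairs have budget $0$.

Let $R\subseteq W$ be a union of units. A \emph{piece} of $R$ is a nonempty union of units $S\subseteq R$ that contains at most one atom, together with an ultrametric $T_S\le H$ on $S$ that agrees with $T$ on that atom. An active pair $e\subseteq R$ that meets $S$ has \emph{charge} $0$ in the following two situations, and charge $1$ otherwise:
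\begin{itemize}
\item $e$ has exactly one endpoint in $S$, and $x(e)=H$;
\item $e\subseteq S$, and $T_S(e)=x(e)<H$.
\end{itemize}
Let $\gain(S)$ be the sum of budget minus charge over these pairs. The \emph{value} of the piece is $\gain(S)+4s|S\cap F|$.

\begin{lemma}\label{lem:search}
Given $R$ and a budget vector, in time $n^{\poly(K)}$ one can either find a piece of positive value or correctly conclude the following.
\begin{quote}
$(\star)$ Every atom in $R$ has gain at most $0$. Every piece of $R$ with a free vertex and at most $4t$ vertices has gain at most $-s$.
\end{quote}
\end{lemma}

We prove this in Section~\ref{sec:search}. The \emph{greedy algorithm} starts with $R=W$ and repeatedly removes a piece of positive value. It \emph{finishes} when $R$ has no free vertex, and it \emph{gets stuck} if $(\star)$ is reported before that.

If it finishes, we put different pieces and leftover atoms at distance $H$. This gives an extension $T'$. Each active pair is charged exactly once, and it is correct in $T'$ if its charge is $0$. Adding the values of the removed pieces gives
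\begin{equation}\label{eq:greedy}
\cost_F(T')\le\sum_eb_e+4s|F|.
\end{equation}

\subsection{LP Definitions and Budgets}

For $u,v,w\in W$, not necessarily distinct, the LP has a variable $y_{uvw}$ that depends only on the set of units $\{[u],[v],[w]\}$. We write $y_{uv}=y_{uuv}$. It also has variables $q_{uv}$ and $q_{uv|w}$, symmetric in $u$ and $v$. Their intended meaning is given by the $0/1$ point $\mu^\circ=(y^\circ,q^\circ)$ of $T^\circ$:
\begin{itemize}
\item $y^\circ_{uvw}=1$ if $u,v,w$ are pairwise at distance less than $H$;
\item $q^\circ_{uv}=1$ if $uv$ is active, positive and wrong, and $y^\circ_{uv}=1$;
\item $q^\circ_{uv|w}=q^\circ_{uv}\,y^\circ_{uvw}$.
\end{itemize}
The LP cost of a pair is $c_e=1-y_e+q_e$ if $e$ is positive, and $c_e=y_e$ if $e$ is negative. For an integer $C$, the polytope $\Pi_C$ is defined by
\begin{gather*}
y_{uu}=1,\qquad0\le y_{uvw}\le y_{uv},\qquad y_{uv}+y_{uw}+y_{vw}-2y_{uvw}\le1,\\
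0\le q_{uv|w}\le\min\{q_{uv},y_{uvw}\},\qquad q_{uv}\le y_{uv},\qquad\textstyle\sum_{e\text{ active}}c_e\le C,
\end{gather*}
and by three further requirements: $y_e=0$ if $e$ joins two different atoms; $q_e=0$ unless $e$ is active and positive; and $q_e=y_e$ if $e$ is active with $x(e)>H$. We have $\mu^\circ\in\Pi_C$ for $C=\cost_F(T^\circ)$.

Put
\[
h(y)=\frac2{2-y}-3y.
\]
A point $\mu=(y,q)\in\Pi_C$ determines two budget vectors:
\[
\begin{array}{c|cc}
&e\text{ positive}&e\text{ negative}\\\hline
b^{(1)}_e&\dfrac{2(1-y_e)+q_e}{2-y_e}&\dfrac{y_e}{2-y_e}\\[3mm]
b^{(2)}_e&1+h(y_e)+\Big(3-\dfrac1{2-y_e}\Big)q_e&1-h(y_e)
\end{array}
\]
All these numbers lie in $[0,2]$, and they vanish on inactive pairs. If $e$ is active and $x(e)>H$, then $b^{(1)}_e=1$ and $b^{(2)}_e=2$. In every case
\begin{equation}\label{eq:three}
b^{(1)}_e+b^{(2)}_e=3c_e.
\end{equation}

\begin{lemma}\label{lem:cut}
Suppose the greedy algorithm gets stuck with $b^{(1)}$ or with $b^{(2)}$. Then one can compute an affine function $\Psi$, with coefficients bounded by a polynomial in $n$, such that $\Psi(\mu)\ge0$ and $\Psi(\mu^\circ)\le-s$.
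\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ext}, assuming Lemmas~\ref{lem:search} and~\ref{lem:cut}]
For each $C\in\{0,\dots,n^2\}$, run the ellipsoid method on $\Pi_C$. At a query point $\mu\in\Pi_C$, run the greedy algorithm with both budget vectors. If both runs finish, stop. By~\eqref{eq:greedy} and~\eqref{eq:three}, one of the two extensions has cost at most $\frac32C+4s|F|$.

Otherwise take $\Psi$ from Lemma~\ref{lem:cut}, and recall that $s\ge1/K$. Round its coefficients to $O(\log(nK))$ bits, so that the rounded function $\tilde\Psi$ is within $1/(4K)$ of $\Psi$ on the unit cube. The inequality $\tilde\Psi\le-1/(2K)$ is violated by $\mu$ and satisfied by $\mu^\circ$. We return it as a cut.

All cuts have bounded encoding length. So after polynomially many queries, the ellipsoid method either has stopped or certifies that no point of $\Pi_C$ satisfies all the cuts~\cite{GLS}. The latter is impossible for $C=\cost_F(T^\circ)$. We return the best extension found over all $C$.
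\end{proof}

\subsection{Constructing the Cuts}

The second cut rests on the following inequality, proved in Section~\ref{sec:triangles}. Put $\kappa(z)=\min\{1,2z\}$.

\begin{lemma}\label{lem:triangle}
Let $0\le a\le\min\{y_1,y_2,y_3\}$ and $y_1+y_2+y_3-2a\le1$. Give each index $i\in\{1,2,3\}$ a sign. Let $\varphi_i=1$ if $i$ is positive, and $\varphi_i=y_i$ if $i$ is negative. Let $g_i=1$ if $i$ is positive and $y_i\le3/4$, and $g_i=0$ otherwise. With $j,k$ denoting the two indices other than $i$, put
\[
I_i=\varphi_j\varphi_ka,\qquad D_i=\varphi_jy_j+\varphi_ky_k-I_i,\qquad
\Gamma_i=\begin{cases}h(y_i)D_i+\kappa(D_i)I_i&i\text{ positive},\\(1-h(y_i))D_i-I_i&i\text{ negative}.\end{cases}
\]
Then
\[
\Phi:=\sum_{i=1}^3\Big(\Gamma_i-\tfrac34g_jg_k(a-y_jy_k)\Big)\ge0.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
Let $R$ be the set on which the algorithm is stuck. Then $R$ contains a free vertex and $(\star)$ holds. Consider any nonempty union of units of $R$ that lies in one open $H$-ball of $T^\circ$. With the distances of $T^\circ$, it is a piece. Since $T^\circ$ is local, its gain is at most $0$, and at most $-s$ if it contains a free vertex. Below, $\mu'=(y',q')$ is the argument of $\Psi$, while $b$ and $y$ are the fixed numbers that come from $\mu$.

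\paragraph{The budgets $b=b^{(1)}$.}
Summing over active pairs $e\subseteq R$, define
\[
\Psi(\mu')=\sum_e(2-y'_e)b_e-\sum_{e\text{ positive}}\big(2(1-y'_e)+q'_e\big)-\sum_{e\text{ negative}}y'_e.
\]
Then $\Psi(\mu)=0$. The value $\Psi(\mu^\circ)$ is the total gain of the pieces into which the open $H$-balls of $T^\circ$ divide $R$. So it is at most $-s$.

\paragraph{The budgets $b=b^{(2)}$.}
For each pair $e$, define $\varphi_e$ and $g_e$ from its sign and from $y_e$, as in Lemma~\ref{lem:triangle}. Let $\bar\varphi_{uv}$ and $\bar g_{uv}$ be their averages over $e\in[u]\times[v]$. (Averaging over groups that must stay together is also used in~\cite{AKV}.)

For a pivot $p\in R$, form a random piece $S_p$ as follows. Each unit $[v]\subseteq R$ with $y^\circ_{pv}=1$ is included independently with probability $\bar\varphi_{pv}$. The unit $[p]$ is always included. Hence $\sum_{p\in R}\mathbb E[\gain(S_p)]\le-s$.

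For $p,v,w\in R$, not necessarily distinct, define the affine functions
\begin{align*}
I'&=\bar\varphi_{pv}\bar\varphi_{pw}\,y'_{pvw},\qquad D'=\bar\varphi_{pv}y'_{pv}+\bar\varphi_{pw}y'_{pw}-I',\\
G_{p;vw}&=\begin{cases}(b_{vw}-1)D'+I'-\bar\varphi_{pv}\bar\varphi_{pw}\,q'_{vw|p}&vw\text{ positive},\\b_{vw}D'-I'&vw\text{ negative},\end{cases}\\
Z_{p;vw}&=\bar g_{pv}\bar g_{pw}\big(y'_{pvw}-y_{pv}y'_{pw}-y_{pw}y'_{pv}+y_{pv}y_{pw}\big).
\end{align*}
Let $\Psi=\frac12\sum_{(p,v,w)\in R^3}\big(G_{p;vw}-\frac34Z_{p;vw}\big)$.

We first evaluate at $\mu^\circ$. If $[v]\ne[w]$, then $I'$ is the probability that $S_p$ contains both $v$ and $w$, and $D'$ is the probability that it contains at least one. So $G_{p;vw}$ is the expected contribution of $vw$ to $\gain(S_p)$. If $[v]=[w]$, that contribution is $0$, while $G_{p;vw}=I'-D'\le0$. Also,
\[
\sum_{v,w}Z_{p;vw}=\Big(\sum_v\bar g_{pv}(y^\circ_{pv}-y_{pv})\Big)^2\ge0.
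\]
Hence $\Psi(\mu^\circ)\le\sum_p\mathbb E[\gain(S_p)]\le-s$.

We now evaluate at $\mu$. Group the terms by the ordered triple of units $(P_1,P_2,P_3)$, which may repeat, and average over the three cyclic shifts. Choose pairs $e_i\in P_j\times P_k$ for $i=1,2,3$, uniformly and independently. Each term is affine in $(\bar\varphi_{pv},\bar g_{pv})$ and, separately, in $(\bar\varphi_{pw},\bar g_{pw})$. So its average is unchanged if we take $e_i$ as the pair $vw$ and replace the barred quantities by their values on $e_j$ and $e_k$.

After this replacement we are in the setting of Lemma~\ref{lem:triangle}, with $y_i=y_{e_i}$ and $a=y_{pvw}$. The $Z$-term is $g_jg_k(a-y_jy_k)$. If $e_i$ is negative, the $G$-term is $\Gamma_i$. If $e_i$ is positive, put $\theta=\varphi_j\varphi_kq_{e_i|p}$, so that $0\le\theta\le\min\{q_{e_i},I_i\}$. The coefficient of $q_e$ in $b^{(2)}_e$ is at least $2$. So the $G$-term is at least
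\[
h(y_i)D_i+I_i+\theta(2D_i-1)\ge\Gamma_i.
\]
Thus each group is at least a positive multiple of an average of values of $\Phi$, and $\Psi(\mu)\ge0$.
\end{proof}

\subsection{Searching for a Piece}\label{sec:search}

\begin{proof}[Proof of Lemma~\ref{lem:search}]
Fix an atom $Q\subseteq R$, or let $Q=\emptyset$, and consider pieces $S$ with $S\cap U=Q$. The value of $S$ is a sum of three parts: a constant; one term for each free $v\in S$, depending only on its distances to $Q$; and one term for each pair $e\subseteq S\cap F$. The last term equals
\[
2\cdot\mathbf 1[x(e)\ne H]-\mathrm{charge}(e)-b_e\in[-3,2].
\]

The search tries every single unit, and it runs the two procedures below for every $Q$. Suppose that no piece of positive value is found. The first part of $(\star)$ then holds. For the second part, let $O$ be a piece with $O\cap U=Q$, $|O|\le4t$, and $m\ge1$ free vertices.

\paragraph{Few free vertices: $m\le s$.}
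For each free $v\in R$, find the attachment to $Q$, at height at most $H$, that maximizes its one-vertex term. Take the $m$ vertices with the largest terms, and form a piece by Fact~\ref{fact:attach}. (If $Q=\emptyset$, put them at distance $H$.) We try this for every $m\le s$.

The value of this piece is at least the value of $O$ minus $5\binom m2$. Hence $\gain(O)+4sm-\frac52sm\le0$, and $\gain(O)\le-s$.

\paragraph{Many free vertices: $m>s$.}
Enumerate all nonempty sets $X\subseteq Q\cup(R\cap F)$ with $|X|\le12K$, and all ultrametrics on $Q\cup X$ that are bounded by $H$ and agree with $T$ on $Q$. There are $n^{O(K)}$ choices, since we can attach one point at a time.

A free vertex $v\in R$ is a \emph{candidate} if $x(v,z)<H$ for some $z\in X$. By~\eqref{eq:degree}, there are at most $24Kt$ candidates. Each candidate is either left out or attached to some $z\in X$, at height $\min\{x(v,z),H\}$ or $H$. So it has at most $24K+1$ labels. By Fact~\ref{fact:attach}, every labeling defines a piece, or the empty set, which has value $0$. Using Lemma~\ref{lem:csp} with $\gamma=(24K^2)^{-2}$, we maximize the value up to an additive error $s^2$. No positive value was found, so every labeling has value at most $s^2\le sm$.

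To compare with $O$, let $X$ consist of $12K$ independent uniform samples from $O$, with the distances of $T_O$. We modify $O$ in two steps.

First, split off every free non-candidate as a piece by itself. Consider a pair $e\subseteq O$ that is separated in this step. Its contribution to the total gain changes by $b_e+1\ge0$ if $x(e)=H$, by $b_e-1\ge0$ if $x(e)>H$, and by at least $-2$ if $x(e)<H$. Suppose a free vertex $v$ has $d$ vertices $w\in O$ with $x(v,w)<H$. The expected loss due to $v$ is at most
\[
2d\,(1-d/|O|)^{12K}\le\frac{2|O|}{12K}.
\]

Second, call $w\in O$ a \emph{partner} of $v$ if $T_O(v,w)=x(v,w)<H$. Attach each remaining free vertex $v$ to its nearest partner $z\in X$, at height $x(v,z)$. If it has no partner in $X$, attach it to any point of $X$ at height $H$. By Fact~\ref{fact:attach}, a charge increases only on a pair $vw$ where $w$ is a partner of a free vertex $v$ and $x(v,w)$ is below the height of $v$. Order the partners of $v$ by distance. The $i$th one is affected only if none of the first $i$ is sampled. So the expected loss due to $v$ is at most
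\[
\sum_{i=1}^{|O|}(1-i/|O|)^{12K}\le\frac{|O|}{12K}.
\]

The expected total loss is at most $3m|O|/(12K)\le sm$. Fix a sample that achieves this. The pieces split off have value at most $0$, and the remaining piece is one of the labelings. Hence $\gain(O)+4sm-sm\le sm$, and $\gain(O)\le-s$.
\end{proof}

\section{Triangle-Based Analysis}\label{sec:triangles}

We prove Lemma~\ref{lem:triangle} separately for each pattern of signs. Write $h_i=h(y_i)$ and $\beta=1-h$. On $[0,1]$, the function $h$ is convex, $h'\le-1$, and
\begin{equation}\label{eq:h}
h(y)=-y+\frac{2(1-y)^2}{2-y}=1-\frac52y+\frac{y^2}{2(2-y)}.
\end{equation}
In particular, $h(y)\ge-y$, $h(y)\ge1-\frac52y$, and $\beta(y)\ge(5y-y^2)/2\ge2y$.

\subsection{Triangles with a Negative Edge}

\paragraph{$(-,-,-)$-triangles.}
Here $D_i=y_j^2+y_k^2-y_jy_ka\ge y_jy_k$. So $\Gamma_i\ge y_jy_k(2y_i-a)\ge0$.

\paragraph{$(+,-,-)$-triangles.}
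Let $1$ be the positive index. Then $D_1\le y_2+y_3$ and $D_2,D_3\ge y_1$. Hence
\[
\Phi\ge-y_1(y_2+y_3)+(2y_2y_1-y_3a)+(2y_3y_1-y_2a)=(y_1-a)(y_2+y_3)\ge0.
\]

\paragraph{$(+,+,-)$-triangles.}
Let $3$ be the negative index, and assume $y_1\ge y_2$. Put
\[
z=y_3,\quad Y=y_1+y_2,\quad P=y_1y_2,\quad M=\kappa(y_1)+\kappa(y_2),\quad G=h_1y_2+h_2y_1.
\]
Let $\gamma=3/4$ if $y_1\le3/4$, and $\gamma=0$ otherwise. We have $D_1=y_2+z(z-a)$ and $D_2=y_1+z(z-a)$, so
\[
\Phi\ge G+(h_1+h_2)z(z-a)+zaM+\beta(z)(Y-a)-a-\gamma(a-P).
\]
We may replace $z$ by $a$ on the right. Indeed, $h_1+h_2\ge-Y$ and
\[
\beta(z)-\beta(a)=(z-a)\Big(3-\frac2{(2-z)(2-a)}\Big)\ge(z-a)(2-a).
\]
So the replacement lowers the bound by at least $(z-a)\big[(1-a)(Y-2a)+a(M-a)\big]$. This is nonnegative, since $Y\ge2a$ and $M\ge2a$.

It remains to prove that
\[
f(a):=G+a^2M+\beta(a)(Y-a)-a-\gamma(a-P)\ge0\qquad\text{for }\max\{0,Y-1\}\le a\le y_2.
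\]
From $M\le2$ and $Y-a\ge a$ we get $f''(a)\le-2+8(1-a)/(2-a)^3\le0$. So it suffices to check the endpoints. By~\eqref{eq:h} and the convexity of $y/(2-y)$,
\begin{equation}\label{eq:G}
G\ge Y-P\Big(5-\frac Y{4-Y}\Big).
\end{equation}

\emph{Case 1: $a=0$ and $Y\le1$.} If $\gamma=0$, then $y_2<1/4$, so $f\ge Y-5P\ge0$. If $\gamma=3/4$, then $P\le Y^2/4$ gives
\[
f\ge Y-\frac{Y^2}4\Big(\frac{17}4-\frac Y{4-Y}\Big)\ge0,
\]
because $Y\big(\frac{17}4-\frac Y{4-Y}\big)$ increases on $[0,1]$ to $\frac{47}{12}<4$.

\emph{Case 2: $a=y_2>0$.} Here $f=y_1+y_2\big(h_1+y_2M-1-\gamma(1-y_1)\big)$. Therefore
\[
f/y_2\ge y_1/y_2+y_2M-\tfrac34-\tfrac74y_1.
\]
If $y_2\le1/2$, then $y_1\ge y_2$ and $M\ge4y_2$ bound this below by $\frac14-\frac74y_2+4y_2^2>0$. If $y_2>1/2$, then $M=2$ and $1/y_2\ge2-y_2$ bound it below by $\frac14y_1+y_2(2-y_1)-\frac34\ge\frac14(1-y_1)\ge0$.

\emph{Case 3: $a=Y-1\ge0$.} Now $M=1+\kappa(y_2)$ and $\frac Y{4-Y}\ge\frac13+\frac49a$. By~\eqref{eq:G},
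\begin{equation}\label{eq:case3}
f\ge1+a-P\big(\tfrac{14}3-\tfrac49a-\gamma\big)+a^2M+\tfrac12(3a-a^2)-\gamma a.
\end{equation}
If $\gamma=3/4$, then $y_2\ge1/4$ and $M\ge3/2$. With $P\le(1+a)^2/4$ we obtain $144f\ge3-14a+35a^2>0$.

If $\gamma=0$ and $a\ge1/2$, then $M=2$ and $\frac{14}3-\frac49a\le\frac{40}9$. The same bound on $P$ gives $f\ge(1+a)(7a-2)/18>0$.

Finally, let $\gamma=0$ and $a<1/2$. Put $\delta=y_1-\frac34>0$. Then $y_2=a+\frac14-\delta$ and $P=\frac34(a+\frac14)-\delta(\frac34-y_2)$. In~\eqref{eq:case3}, replace $P$ by $\frac34(a+\frac14)$ and $M$ by $M_0=\min\{2,\frac32+2a\}$. This does not increase the bound. If $y_2\ge1/2$, then $M=M_0$. If $y_2<1/2$, the first replacement lowers the bound by at least $\delta$, and the second raises it by at most $2\delta a^2\le\delta$. Thus
\[
f\ge\tfrac18-\tfrac{11}{12}a+\big(M_0-\tfrac16\big)a^2.
\]
For $M_0=2$, the right side is $\frac{11}6(a-\frac14)^2+\frac1{96}$. For $M_0=\frac32+2a$, the inequality $2a^3\ge a^2-a/8$ gives $24f\ge3-25a+56a^2>0$.

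\subsection{$(+,+,+)$-Triangles}

Assume $y_1\ge y_2\ge y_3$. Here $I_i=a$ and $D_i=y_j+y_k-a\ge\max\{y_j,y_k\}$. Put
\[
\bar y_i=1-y_i,\qquad p_i=y_i-a\ge0,\qquad\sigma=1-a-p_1-p_2-p_3\ge0.
\]
Then $\bar y_i=p_j+p_k+\sigma$ and $D_i=1-p_i-\sigma$. By~\eqref{eq:h},
\begin{equation}\label{eq:ppp}
h_iD_i+a=\frac{2\bar y_i^2}{1+\bar y_i}D_i+\sigma y_i-\bar y_ip_i.
\end{equation}

\paragraph{Case 1: $y_2>3/4$.}
All products $g_jg_k$ vanish, and all $D_i$ exceed $3/4$. Also $\bar y_3\le\bar y_1+\bar y_2<1/2$. Using~\eqref{eq:ppp} and $p_i\le(\bar y_j+\bar y_k)/2$, we get
\[
\Phi\ge\sum_i\bar y_i^2-(\bar y_1\bar y_2+\bar y_1\bar y_3+\bar y_2\bar y_3)\ge0.
\]

\paragraph{Case 2: $y_1>3/4\ge y_2$.}
Put $u=p_2+p_3\le\bar y_1<1/4$, $\delta=p_2-p_3$, and $w=(\bar y_2+\bar y_3)/2\ge1/4$. Then $w=p_1+\sigma+u/2$, and
\begin{gather*}
\bar y_1p_1\le u(w-u/2)+\sigma y_1,\qquad\bar y_2p_2+\bar y_3p_3=wu-\delta^2/2,\\
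a-y_2y_3=p_1+\sigma-\bar y_2\bar y_3=w-u/2-w^2+\delta^2/4.
\end{gather*}
We have $D_2,D_3\ge3/4$, and $w^2/(1+w)$ is convex in $w$. So~\eqref{eq:ppp} gives $\Phi\ge\Lambda(w,u)-a(1-\kappa(D_1))$, where
\[
\Lambda(w,u)=\frac{3w^2}{1+w}-\frac34w(1-w)-2wu+\frac38u+\frac12u^2.
\]
For $w\ge1/4\ge u$ we have $\partial\Lambda/\partial w\ge\frac{27}{25}-\frac38-\frac12>0$. Hence
\[
\Lambda(w,u)\ge\Lambda(\tfrac14,u)=\tfrac1{640}+\tfrac12(u-\tfrac18)^2>0.
\]
This settles the case $D_1\ge1/2$. If $D_1<1/2$, then $w>1/2$, so $\Lambda(w,u)\ge\Lambda(\frac12,u)\ge\frac5{16}-\frac58u\ge\frac5{32}$. This exceeds $a(1-2D_1)\le D_1(1-2D_1)\le\frac18$.

\paragraph{Case 3: $y_1\le3/4$.}
Let $y$ be the mean of the $y_i$, and put $\Delta=\sum_i(y_i-y)^2$. We have $D_i=(2y-a)-(y_i-y)$. The tangent to $h$ at $y$, together with $h'\le-1$, gives
\[
\sum_ih_iD_i\ge3h(y)(2y-a)+\Delta.
\]
Also $y_1y_2+y_1y_3+y_2y_3=3y^2-\Delta/2$.

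Put $\nu=\min\{1,3y/2\}$. We claim that $\sum_i\kappa(D_i)\ge2\kappa(y_1)+\kappa(y_2)\ge3\nu$. The second inequality is clear if $y_2\ge1/2$ or $y_1<1/2$. Otherwise it follows from $2+2y_2\ge\frac32(y_1+2y_2)$. Therefore
\[
\Phi/3\ge f(a):=h(y)(2y-a)-\tfrac34(a-y^2)+\nu a.
\]
The function $f$ is affine and $\max\{0,(3y-1)/2\}\le a\le y$, so we check the endpoints.
\begin{itemize}
\item If $a=0$ and $y\le1/3$, then $h(y)>0$, so $f\ge0$.
\item If $a=y$, then $h(y)+\nu\ge1-y$, so $f\ge y(1-y)/4\ge0$.
\item If $a=(3y-1)/2$, use the tangent at $3/4$, namely $h(y)\ge(16-43y)/25$. For $\nu=1$ this gives $200f\ge39-33y-22y^2$, which is positive for $y\le3/4$. For $\nu=3y/2$ it gives $200f\ge139-483y+428y^2$, which has negative discriminant.
\end{itemize}
This proves Lemma~\ref{lem:triangle}, and with it Theorems~\ref{thm:ext} and~\ref{thm:main}. \qed

\begin{thebibliography}{99}

\bibitem{ACN} N. Ailon, M. Charikar, and A. Newman. Aggregating inconsistent information: Ranking and clustering. \emph{J. ACM}, 55(5), 2008.

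\bibitem{AKLL} H.-C. An, M.-J. Kao, C. Lee, and M.-T. Lee. Handling LP-rounding for hierarchical clustering and fitting distances by ultrametrics. In \emph{FOCS}, 2025. arXiv:2504.06700.

\bibitem{AKK} S. Arora, D. Karger, and M. Karpinski. Polynomial time approximation schemes for dense instances of NP-hard problems. \emph{J. Comput. Syst. Sci.}, 58(1), 1999.

\bibitem{AKV} S. Azizeddin, E. Kipouridis, and N. Varma. Constrained correlation clustering: Towards optimality. arXiv:2608.05700, 2026.

\bibitem{BLL} S. Bandyapadhyay, W. Lochet, D. Lokshtanov, S. Saurabh, C. Sonar, V. Surianarayanan, and J. Xue. How to fix a broken metric: A linear kernel, tight bounds, and tree metrics. arXiv:2610.07690, 2026.

\bibitem{BRS} B. Barak, P. Raghavendra, and D. Steurer. Rounding semidefinite programming hierarchies via global correlation. In \emph{FOCS}, 2011.

\bibitem{CCLLNV} N. Cao, V. Cohen-Addad, E. Lee, S. Li, A. Newman, and L. Vogl. Understanding the cluster linear program for correlation clustering. In \emph{STOC}, 2024.

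\bibitem{CG} M. Charikar and R. Gao. Improved approximations for ultrametric violation distance. In \emph{SODA}, 2024. arXiv:2311.04533.

\bibitem{CGW} M. Charikar, V. Guruswami, and A. Wirth. Clustering with qualitative information. \emph{J. Comput. Syst. Sci.}, 71(3), 2005.

\bibitem{CMSY} S. Chawla, K. Makarychev, T. Schramm, and G. Yaroslavtsev. Near optimal LP rounding algorithm for correlation clustering on complete and complete $k$-partite graphs. In \emph{STOC}, 2015.

\bibitem{CDKPT} V. Cohen-Addad, D. Das, E. Kipouridis, N. Parotsidis, and M. Thorup. Fitting distances by tree metrics minimizing the total error within a constant factor. In \emph{FOCS}, 2021.

\bibitem{CFLM} V. Cohen-Addad, C. Fan, E. Lee, and A. de Mesmay. Fitting metrics and ultrametrics with minimum disagreements. In \emph{FOCS}, 2022.

\bibitem{CLLN} V. Cohen-Addad, E. Lee, S. Li, and A. Newman. Handling correlated rounding error via preclustering: A 1.73-approximation for correlation clustering. In \emph{FOCS}, 2023.

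\bibitem{CLN} V. Cohen-Addad, E. Lee, and A. Newman. Correlation clustering with Sherali--Adams. In \emph{FOCS}, 2022.

\bibitem{CLPTYZ} V. Cohen-Addad, D. R. Lolck, M. Pilipczuk, M. Thorup, S. Yan, and H. Zhang. Combinatorial correlation clustering. In \emph{STOC}, 2024.

\bibitem{FKW} M. Farach, S. Kannan, and T. Warnow. A robust model for finding optimal evolutionary trees. In \emph{STOC}, 1993.

\bibitem{FGM} F. V. Fomin, P. A. Golovach, and Y. H. More. Ultrametric violation distance: Polynomial kernel and FPT algorithm. arXiv:2608.09546, 2026.

\bibitem{GS} D. Garc\'ia-Soriano and A. Schohn. Approximate dual separation for the cluster LP: a 1.387-approximation for correlation clustering. arXiv:2607.27829, 2026.

\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz, and A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{HM} D. S. Hochbaum and W. Maass. Approximation schemes for covering and packing problems in image processing and VLSI. \emph{J. ACM}, 32(1), 1985.

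\bibitem{Kip} E. Kipouridis. Fitting tree metrics with minimum disagreements. In \emph{ESA}, 2023.

\bibitem{RT} P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{SODA}, 2012.

\end{thebibliography}

\appendix
\section{Omitted Proofs}

\subsection{Proof of Lemma~\ref{lem:csp}}\label{app:csp}

We follow the conditioning argument of~\cite{BRS,RT}. Assume $\lambda\ge2$, and let $L=\lceil5\gamma^{-2}\ln\lambda\rceil$. Solve the Sherali--Adams relaxation that has consistent distributions on all sets of at most $L+2$ variables.

Let $u,v,w_1,\dots,w_L$ be independent uniform indices. The chain rule for mutual information gives
\[
\sum_{i=0}^{L-1}\mathbb E\big[I(X_u;X_v\mid X_{w_1},\dots,X_{w_i})\big]\le\ln\lambda.
\]
So for some fixed tuple of fewer than $L$ variables, the conditional mutual information averaged over $u,v$ is at most $(\ln\lambda)/L$.

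Sample this tuple from its local distribution, and then sample every variable independently from its conditional marginal. The one-variable terms keep their expectations. Each two-variable term loses at most $6$ times the total variation distance between the conditional joint distribution and the product of its marginals. By Pinsker's inequality and concavity, the expected total loss is at most $3N^2\sqrt{(\ln\lambda)/(2L)}\le\gamma N^2$.

To derandomize, enumerate the tuple and its labels, and apply the method of conditional expectations to the independent choices. \qed

\end{document}
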